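\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newenvironment{pf}[1][Proof]{\medskip\noindent{\sc #1.}\ }{\hfill$\#$\medskip}
\title{A Cohn-Vossen Inequality and Curvature Decay for Nonnegatively Curved K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that on a complete K\"ahler manifold of complex dimension $n$ with nonnegative bisectional curvature, the integral of the scalar curvature over any ball of radius $r$ is at most $C(n)r^{2n-2}$. Neither a volume growth condition nor an upper curvature bound is assumed. This answers the scalar curvature case of Yau's problem on the Cohn-Vossen inequality for such manifolds, and removes the maximal volume growth hypothesis from the integral curvature estimate of Chen and Zhu. Our constant is explicit and vanishes at the optimal rate as the asymptotic volume ratio tends to one.
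\end{abstract}

\section{Introduction}

The subject of this paper is the amount of curvature that a ball in a nonnegatively curved K\"ahler manifold can carry. Let $M$ be a complete K\"ahler manifold of complex dimension $n$. We write $R$ for its Riemannian scalar curvature, $d_x$ for the distance from $x$, and $b_n=\pi^n/n!$ for the volume of the unit ball of $\C^n$. When the Ricci curvature is nonnegative, the asymptotic volume ratio is
$$\theta=\lim_{r\to\infty}\frac{\Vol(B(x,r))}{b_nr^{2n}}\in[0,1].$$

Chen and Zhu (\cite{CZ}, Theorem 3) proved that if the curvature operator is bounded and nonnegative and $\theta>0$, then
\begin{equation}\label{cz}
\int_{B(x,r)}\frac{R}{d_x^{2n-2}}\,dV\le C\log(2+r),
\end{equation}
with $C$ depending on $M$. Ni \cite{Ni} obtained quadratic decay of the average of $R$ for bounded nonnegative bisectional curvature and $\theta>0$. The boundedness was removed through the work of Liu \cite{Liu1}, who later found precise asymptotic relations in this case \cite{Liu2}. Liu and Sz\'ekelyhidi \cite{LS} in the polarized case, and recently W.~Jiang and Liu \cite{JL} in general, bounded the integral of $R$ over noncollapsed K\"ahler balls with Ricci curvature bounded below. All these results require a lower bound on the volume ratio.

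Yau (\cite{Yau}, Problem 9) asked whether $r^{2-m}\int_{B(x,r)}R$ stays bounded as $r\to\infty$ on every complete Riemannian $m$-manifold with nonnegative Ricci curvature, whatever its volume growth. In this generality counterexamples were recently announced by Hao and J.~Zhu \cite{HZ}, and for the local version by Xu \cite{Xu}. For nonnegative sectional curvature Petrunin \cite{Pe} proved a bound $C(m)$, which Y.~Jiang and N.~Li \cite{JLi} refined to $C(m)(1-\theta)$. For nonnegative bisectional curvature, Shi and Yau \cite{SY} obtained a bound under additional boundedness and pinching assumptions. Our main result needs no additional assumption.

\begin{Theorem}\label{T1}
Let $M$ be a complete K\"ahler manifold of complex dimension $n$ with nonnegative holomorphic bisectional curvature. Then for all $x\in M$ and $r>0$,
\begin{equation}\label{main}
\int_{B(x,r)}(r^2-d_x^2)\,R\,dV\le 8n\,(1-\theta^{1/n})\,b_nr^{2n}.
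\end{equation}
If the universal cover of $M$ has no compact de Rham factor, then $8n$ may be replaced by $4n$. This is so when $\theta>0$, and when $M$ is noncompact with positive bisectional curvature at some point.
\end{Theorem}

\noindent{\bf Corollary} {\it Let $M$ be as in Theorem \ref{T1} and put $C_n=8en^2b_n$. For all $x\in M$ and $0<s<r$,
\begin{gather}
\int_{B(x,r)}R\,dV\le C_n(1-\theta)\,r^{2n-2},\label{cv}\\
\int_{B(x,r)\setminus B(x,s)}\frac{R}{d_x^{2n-2}}\,dV\le C_n(1-\theta)\Big(1+(2n-2)\log\frac rs\Big).\label{log}
\end{gather}}

Thus \eqref{cz} holds with no volume hypothesis, with bisectional curvature in place of the curvature operator, and with a dimensional coefficient in front of the logarithm. A curvature bound is needed only to make the contribution of $B(x,1)$ uniform in $x$. Moreover, if $\Vol(B(x,r))\ge cr^\alpha$ for large $r$, then the average of $R$ over $B(x,r)$ is $O(r^{2n-2-\alpha})$. This improves the linear decay of \cite{CZ}, Theorem 2, whenever $\alpha>2n-1$.

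To our knowledge, the growth bound \eqref{cv} was open for $\theta=0$ even with a constant depending on $M$. It is the case $k=1$, under nonnegative bisectional curvature, of Yang's question \cite{Ya} on the boundedness of $r^{2k-2n}\int_{B(x,r)}Ric^k\wedge\omega^{n-k}$. The case $k=n$ was proved for positive bisectional curvature by Datar, Pingali and Seshadri \cite{DPS}. We do not treat $k\ge2$.

Theorem \ref{T1} comes from an inequality that holds under a weaker curvature condition. Let $\omega$ be the K\"ahler form and $dd^c=\frac{\sqrt{-1}}2\partial\bar\partial$, so that $\omega=dd^c|z|^2$ on $\C^n$ and $dV=\omega^n/n!$. By a {\it pole of weight $\lambda>0$ at $x$} we mean a compactly supported function $u\le0$ such that

(i) $u$ is smooth and $\omega+dd^cu\ge0$ on $M\setminus\{x\}$;

(ii) $u-\lambda\log|z|^2$ is smooth in some holomorphic chart $z$ centered at $x$.

\noindent The supremum of the possible weights is a kind of Seshadri constant.

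\begin{Theorem}\label{T2}
Let $M$ be a complete K\"ahler manifold of complex dimension $n$ with nonnegative holomorphic sectional curvature. If there is a pole of weight $\lambda$ at $x$, then
$$\int_M(\lambda-d_x^2)_+\,R\,dV\le 4n\,b_n\lambda^n.$$
If the Ricci curvature is also nonnegative, the right side may be multiplied by $1-\theta^{1/n}$.
\end{Theorem}

The proof compares the initial and the asymptotic slope of Mabuchi's K-energy along an approximate geodesic of K\"ahler potentials running from $0$ towards $u$. On compact manifolds such slope inequalities are due to Donaldson \cite{Do}, X.X.~Chen \cite{Ch} and Berman--Berndtsson \cite{BB}. The degeneration we use corresponds to the deformation to the normal cone studied by Ross and Thomas \cite{RT}. We work with Chen's $\eps$-geodesics and truncate the entropy as in \cite{BB} and \cite{CLP}. The barrier in Lemma \ref{Lf} is in the spirit of Liu's three circle theorem \cite{Liu3}. What we add is a localization to open manifolds, in which the velocity of the geodesic serves as a cut-off function, and the observation that the resulting inequality controls the curvature of balls regardless of collapsing.

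The paper has six sections. Poles of arbitrary weight are constructed in Section 2. In Section 3 we solve the approximate geodesic equation and estimate its solution. Theorem \ref{T2} is proved in Section 4, and Theorem \ref{T1} and the Corollary in Section 5. The last section gives examples showing how close the estimates are to being optimal.

\section{The Construction of Poles}

We start from a part of the structure theorem of Ni and Tam.

\begin{Lemma}[Ni--Tam \cite{NT}]\label{NT}
A complete noncompact simply connected K\"ahler manifold with nonnegative bisectional curvature splits isometrically and holomorphically as $N\times M'$, where $N$ is compact (possibly a point) and $M'$ carries a smooth strictly plurisubharmonic function with bounded gradient.
\end{Lemma}

\begin{Lemma}\label{pole}
Let $M$ be a complete noncompact K\"ahler manifold with nonnegative bisectional curvature, carrying a smooth strictly plurisubharmonic function $\eta$ with bounded gradient. Then there are poles of every weight at every point.
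\end{Lemma}

\begin{pf}
By the complex Hessian comparison theorem \cite{LW}, $dd^cd_p^2\le\omega$ as currents for every $p\in M$. Taking an infimum, we see that the squared distance to any nonempty closed set satisfies the same inequality.

Fix $x$ and $\lambda$, and normalize $\eta$ by $\eta(x)=0$, $|\nabla\eta|\le1$. Take a relatively compact chart $U=\{|z|<1\}$ centered at $x$. Let $\chi,\chi_1\in C_c^\infty(U)$ take values in $[0,1]$, with $\chi=1$ near $x$ and $\chi_1=1$ on $\supp\chi$. For $A$ large, the form $\gamma=A\chi_1dd^c\eta$ satisfies
$$\gamma+\lambda\,dd^c(\chi\log|z|^2)\ge0\quad\mbox{on }M\setminus\{x\}.$$
Choose $B$ such that $A\eta+B-d_x^2/4>0$ on $\overline U$, and set
$$v=\max\Big\{A\eta+B-\frac14d_x^2,\ 0\Big\}-\frac14\operatorname{dist}^2\big(\cdot\,,M\setminus B(x,r)\big).$$
The first term has compact support. Hence for large $r$ we have $U\subset B(x,r)$, and the continuous function $v$ is nonpositive, vanishes outside $B(x,r)$, and satisfies $dd^cv\ge\gamma-\frac12\omega$.

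For any $s>0$, Richberg's approximation theorem \cite{Ri} gives a smooth $\tilde v$ with $|\tilde v-v|<s$ and $dd^c\tilde v\ge\gamma-\frac34\omega$. Fix $\zeta\in C_c^\infty(B(x,r+2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(x,r+1)$. Let $\hat v$ be $\tilde v-2s$ on $B(x,r+1)$. Outside $B(x,r)$ let it be a regularized maximum of $\tilde v-2s$ and $-4s\zeta$, with smoothing parameter less than $s/4$. The two definitions agree on the overlap. For small $s$, the function $\hat v$ is smooth, nonpositive and compactly supported, and $dd^c\hat v\ge\gamma-\frac34\omega$. So $u=\hat v+\lambda\chi\log|z|^2$ is a pole of weight $\lambda$.
\end{pf}

\noindent{\bf Remark 2.3} For fixed $x$, the numbers $A$, $B$, $r$ above can be taken to be $O(1+\lambda)$. Thus a large ball $B(x,r)$ supports a pole of weight $cr$. By Stokes' theorem its volume is then at least $b_n(cr)^n$, which is the growth rate found in \cite{CZ}, Theorem 1.

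\section{The Geodesic Equation and Preliminary Estimates}

In this section and the next, $M$ is as in Theorem \ref{T2} and $u$ is a pole of weight $\lambda$ at $x$. Put $\sigma=-dd^c\log\det(g_{\alpha\bar\beta})$, so that $\tr_\omega\sigma=R/4$. By Berger's averaging formula, $R\ge0$. With our conventions $|\partial f|_\omega^2=|\nabla f|^2/4$ for real $f$.

By Sard's theorem there is a smooth proper function $h\ge0$ on $M$ which vanishes near $\supp u\cup\overline{B(x,\sqrt\lambda)}$ and has no critical value in $(0,1]$. If $M$ is compact we take $h\equiv0$. Put $K=\{h=0\}$, and fix $A>0$ with $-A\omega\le\sigma\le A\omega$ on $\{h\le1\}$.

We shall use a large parameter $T\ge1$ and a parameter $\eps>0$ which is small depending on $T$. Constants $C$ are independent of both. Positive constants $C_T$, $c_T$ may depend on $T$ but not on $\eps$.

The function $E=e^{u/\lambda}$ is smooth on $M$, and $0\le E\le\min\{1,Cd_x^2\}$. After rescaling $z$ we have $E=|z|^2(1+O(|z|))$ near $x$. Set
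$$\psi=\lambda\log\frac{E+e^{-T}}{1+e^{-T}},\qquad\omega_\psi=\omega+dd^c\psi.$$
Let $w$ be the coordinate on $\Sigma=\C/2\pi\sqrt{-1}\,\mathbb Z$, and put $t=w+\bar w$ and $\beta=\frac{\sqrt{-1}}2dw\wedge d\bar w$. Forms on $M$ are pulled back to $M\times\Sigma$ without change of notation. Since $\log(e^a+e^b)$ is convex, the function $P=\lambda\log(E+e^{-t})$ satisfies
\begin{equation}\label{P}
\omega+dd^cP\ge\frac{e^{-t}}{E+e^{-t}}\,\omega\quad\mbox{on }M\times\Sigma.
\end{equation}
The function $\psi$ is smooth, vanishes outside $\supp u$, and satisfies
\begin{equation}\label{psi}
\max\{u,-2\lambda T\}\le\psi\le0,\qquad\frac{\omega}{1+e^T}\le\omega_\psi\le Ce^T\omega.
\end{equation}
As $T\to\infty$, $\psi$ converges smoothly to $u$ away from $x$. So Stokes' theorem and property (ii) give
\begin{equation}\label{atom}
\lim_{s\to0}\lim_{T\to\infty}\int_{|z|<s}\omega_\psi^n=(\pi\lambda)^n.
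\end{equation}

Now define
$$\rho=h+\frac{4t(t-T)}{T^2},\qquad X=\{\rho\le0\}\subset M\times\Sigma.$$
Then $X$ is compact with smooth boundary, and over $K$ it is the product $K\times\{0\le t\le T\}$. We consider the Dirichlet problem
\begin{equation}\label{MA}
\left\{\begin{array}{ll}
\Omega:=\omega+dd^c\Phi>0,\quad\Omega^{n+1}=(n+1)\,\eps\,\omega^n\wedge\beta&\mbox{on }X,\\[2mm]
\Phi=t\psi/T&\mbox{on }\partial X.
\end{array}\right.
\end{equation}
The boundary value is $\psi$ on $K\times\{t=T\}$ and zero elsewhere. The domain need not be pseudoconvex, so we use the following theorem of B.~Guan \cite{Gu}, in its form for K\"ahler manifolds (see \cite{Bl}, \cite{Bo}).

\begin{Lemma}[Guan, B\l ocki]\label{Guan}
Let $(X,\widehat\Omega)$ be a compact K\"ahler manifold of dimension $m$ with smooth nonempty boundary, and let $\nu$ be a smooth positive volume form. For every $\eps>0$ with $\eps\nu\le\widehat\Omega^m$ there is a unique $v\in C^\infty(X)$ such that $v|_{\partial X}=0$, $\widehat\Omega+dd^cv>0$ and $(\widehat\Omega+dd^cv)^m=\eps\nu$. The gradient of $v$ on $X$, and its tangential and tangential-normal second derivatives on $\partial X$, are bounded independently of $\eps$.
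\end{Lemma}

No uniform bound on the double normal derivative is asserted here. We shall estimate it in Lemma \ref{Lo}.

Fix $a=a(T)\in(0,1]$ so small that $\pm4a\,dd^ch\le\omega/(1+e^T)$ on $\{h\le1\}$. Let $\ell(t)$ be the affine function which agrees with $\lambda\log(1+e^{-t})$ at $t=0$ and $t=T$. Set
$$v_1=\psi+a\rho,\qquad v_2=-2\lambda t+a\rho,\qquad v_3=P-\ell+a\rho.$$

\begin{Lemma}\label{Lex}
For small $\eps$, problem \eqref{MA} has a smooth solution which is independent of $\operatorname{Im}w$ and satisfies the derivative bounds of Lemma \ref{Guan}. Moreover
\begin{equation}\label{bar}
\max\{v_1,v_2,v_3\}\le\Phi\le c_T\eps\rho\le0.
\end{equation}
\end{Lemma}

\begin{pf}
We have $dd^c\rho=dd^ch+8T^{-2}\beta$. By \eqref{P} and \eqref{psi}, $\omega+dd^cv_i>0$ on $X$ and $v_i\le t\psi/T$ on $\partial X$. For $v_3$ we use here that $P\le\lambda\log(1+e^{-t})\le\ell$.

To attain the boundary values, consider $v_0=t\psi/T+b\rho+N\rho^2$. Here $b\ge2a$ is a smooth function on $M$ which equals $2a$ outside a compact subset of the interior of $K$. On the complex tangent spaces of $\partial X$, the form $\omega+dd^cv_0$ restricts to $\omega$ or $\omega_\psi$ over the interior of $K$, and to $\omega+2a\,dd^c\rho$ elsewhere. Hence, for any such $b$ and large $N$, it is positive on a collar $\{-s\le\rho\le0\}$.

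Over $\supp u$, the Lipschitz function $\max\{v_1,v_2\}-t\psi/T$ vanishes at $t=0$ and $t=T$, so it is at least $C_T\rho$. Choose $b\ge C_T+1$ on $\supp u$. Away from $\supp u$ we have $v_1=a\rho$ and $b\ge2a$. Therefore $v_0<\max\{v_1,v_2\}$ on $\{\rho=-s\}$ when $s$ is small.

For small $s'>0$, let $\widehat\Phi$ be a regularized maximum of $v_0$, $v_1-s'$ and $v_2-s'$, with $v_0$ omitted outside the collar. If the smoothing parameter is small enough, then $\widehat\Phi$ is smooth, it equals $v_0$ near $\partial X$, and $\widehat\Omega=\omega+dd^c\widehat\Phi>0$. Lemma \ref{Guan} now gives the solution. Its uniqueness gives the independence of $\operatorname{Im}w$.

For small $\eps$, each $v_i$ is a subsolution of \eqref{MA}, and $c_T\eps\rho$ with $c_T=2^{-n-3}T^2$ is a supersolution. The comparison principle yields \eqref{bar}.
\end{pf}

We denote $t$-derivatives by dots and write $\omega_t$ for the restriction of $\Omega$ to a slice $w=\mathrm{const}$. On $K$ we have $\omega_0=\omega$ and $\omega_T=\omega_\psi$. Put
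$$f=-\dot\Phi,\qquad f_t=f(\cdot,t),\qquad F=\log\frac{\omega_t^n}{\omega^n},\qquad L=\tr_\Omega dd^c.$$
The equation in \eqref{MA} reads
\begin{equation}\label{geo}
(\ddot\Phi-|\partial f_t|^2_{\omega_t})\,\omega_t^n=\eps\,\omega^n.
\end{equation}
In particular $f$ is decreasing in $t$. Differentiating \eqref{MA} in $w$, and using that $\partial_i\dot\Phi=\Omega_{i\bar w}$ in product coordinates, we get
\begin{equation}\label{id}
Lt=Lf=0,\quad|\partial t|_\Omega^2=\frac{e^F}\eps,\quad\langle\partial t,\partial f\rangle_\Omega=-1,\quad|\partial f|^2_\Omega=\ddot\Phi.
\end{equation}
By \eqref{MA} we have $-dd^c\log\det\Omega=\sigma$. Let $\mathbf e$ be an $\Omega$-unit $(1,0)$-vector orthogonal to the slice. The Bochner formula for the holomorphic form $dw=\partial t$ gives
\begin{equation}\label{Boch}
LF=L\log|dw|^2_\Omega\ge\sigma_{\mathbf e\bar{\mathbf e}}=\tr_\Omega\sigma-\tr_{\omega_t}\sigma.
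\end{equation}

Let $\Gamma$ be the part of $\partial X$ lying over $M\setminus\supp u$. Near $\Gamma$, \eqref{bar} gives $a\rho\le\Phi\le c_T\eps\rho$. Hence
\begin{equation}\label{normal}
d\Phi=a'd\rho\quad\mbox{on }\Gamma,\qquad\mbox{where }c_T\eps\le a'\le a.
\end{equation}

\begin{Lemma}\label{Lf}
Over $M\setminus\supp u$ we have $|f|\le4/T$. On $K$ we have
\begin{gather}
|f_t|\le C,\qquad f_t\le\frac{1-u}{t},\label{fup}\\
f_T\ge\frac{\lambda}{1+e^TE}-\frac CT,\qquad f_0\ge\lambda-d_x^2-\frac CT.\label{flow}
\end{gather}
\end{Lemma}

\begin{pf}
By \eqref{normal}, $|f|\le4/T$ on $\Gamma$. The $t$-interval over a point outside $\supp u$ has both ends on $\Gamma$, and $f$ is monotone on it. This proves the first assertion.

Over $K$, the barrier $v_2$ touches $\Phi$ at $t=0$, so $f_0\le2\lambda+4$. The barrier $v_3$ touches $\Phi$ at $t=T$ and $|\ell'|\le C/T$, which gives the lower bound for $f_T$. Monotonicity then gives $|f_t|\le C$ and $tf_t\le-\Phi\le-v_1\le1-u$.

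It remains to bound $f_0$ from below. Set
$$W=(e^t-1)d_x^2-\lambda t+C_0t/T.$$
Since $\psi\le\lambda\log(1+Ce^Td_x^2)-\lambda T$, we can choose $C_0>0$ independent of $T$ such that $\psi\le W(\cdot,T)$. Also $W=0$ at $t=0$, and $W\ge0$ wherever $d_x^2\ge\lambda$. Thus $\Phi\le W$ on $\partial X$.

Suppose that $\Phi-W$ has an interior maximum at a point over $y\in M$. If $y=x$, then $\ddot\Phi\le0$ there, contrary to \eqref{geo}. Otherwise let $\gamma$ be a unit speed minimal geodesic from $x$ to $y$, of length $l$. For small $s>0$ the function $q=(s+d_{\gamma(s)})^2$ is smooth near $y$, and $q\ge d_x^2$ with equality at $y$. Put $Z=\frac12(\gamma'-\sqrt{-1}J\gamma')$ at $y$.

Since the holomorphic sectional curvature is nonnegative, the second variation formula gives $\nabla^2d_{\gamma(s)}(J\gamma',J\gamma')\le1/(l-s)$. Hence $Zq=l$ and $q_{Z\bar Z}\le\frac12+\frac{l}{2(l-s)}$. For $V=\partial_w-lZ$, the second derivative test now gives
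$$\Omega_{V\bar V}\le l^2+l^2e^t-2l^2e^t+l^2(e^t-1)q_{Z\bar Z}\le l^2(e^t-1)\frac{s}{2(l-s)}.$$
Letting $s\to0$ contradicts $\Omega>0$. So $\Phi\le W$ on $X$, and differentiating at $t=0$ completes the proof.
\end{pf}

\begin{Lemma}\label{Lo}
We have $F\le C_T|\log\eps|$ on $X$, and for $0<t<T$,
\begin{equation}\label{mass}
\int_K(1-u)\,\omega\wedge\omega_t^{n-1}\le C.
\end{equation}
\end{Lemma}

\begin{pf}
At a point of $\partial X$, write $\Omega$ as a matrix in an $(\omega+\beta)$-unitary frame whose first $n$ vectors span the complex tangent space. Its determinant is $\eps$. By Lemma \ref{Lex}, the tangential block $S$ and the mixed column $\mathbf b$ are bounded by $C_T$.

On $\Gamma$ the function $\Phi$ vanishes, so by \eqref{normal} the block $S$ is the restriction of $\omega+a'dd^c\rho$. On the rest of $\partial X$ it is $\omega$ or $\omega_\psi$. Thus $S\ge c_T\eps$ in all cases, and the last diagonal entry satisfies
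$$\eps/\det S+\mathbf b^*S^{-1}\mathbf b\le C_T\eps^{-n}.$$
This bounds $F$ on $\partial X$ as required. By \eqref{id}, \eqref{Boch} and $L\Phi=n+1-\tr_\Omega\omega$,
$$L(F-A\Phi+t^2)\ge2e^F/\eps-A(n+1).$$
Since $|\Phi|\le C_T$, the maximum principle gives the bound on all of $X$.

The slice $D_t=\{\rho(\cdot,t)\le0\}$ is a smooth compact domain in $M$. On it $\Phi\ge v_1$, with equality on $\partial D_t$, and both functions are $\omega$-plurisubharmonic. By Stokes' theorem,
\begin{align*}
\int_{D_t}\omega\wedge\omega_t^{n-1}&\le\int_{D_t}\omega\wedge(\omega_\psi+a\,dd^ch)^{n-1}\\
&=\int_{D_t}\omega\wedge(\omega+a\,dd^ch)^{n-1}\le C.
\end{align*}
Lelong's monotonicity formula for the closed positive form $\omega_t^{n-1}$ then gives $\int_{|z|<s}\omega\wedge\omega_t^{n-1}\le Cs^2$ for small $s$. As $u$ has only a logarithmic singularity, \eqref{mass} follows by summing over dyadic annuli.
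\end{pf}

\section{The Curvature Integral Estimate}

Fix $\kappa\in(0,\lambda)$. Choose $\kappa_0\in(0,\kappa)$ and a smooth function $\xi$ on $\mathbb R$ with
$$\xi=0\mbox{ on }(-\infty,\kappa_0],\qquad\xi=1\mbox{ on }[\kappa,\infty),\qquad0\le\xi'\le\frac{1+\kappa}\kappa.$$
Its primitive $\Xi(s)=\int_{-\infty}^s\xi$ satisfies $(s-\kappa)_+\le\Xi(s)\le s_+$. Constants may now depend on $\xi$.

We take $T>4/\kappa_0$. By Lemma \ref{Lf}, the functions $\xi(f)$ and $\Xi(f)$ then vanish over the complement of $\supp u$. So the integrations by parts over $K$ below have no boundary terms. We write $o(1)$ for a quantity $Y$ with $\limsup_{T\to\infty}\limsup_{\eps\to0}|Y|=0$.

\begin{Lemma}\label{slope}
We have
$$Q:=\frac14\int_K\Big(\Xi(f_0)R+\xi'(f_0)|\nabla f_0|^2\Big)\omega^n\le n(\pi\lambda)^n+o(1).$$
\end{Lemma}

\begin{pf}
For $\delta\in(0,1)$ set
$$H=\log\big((1-\delta)e^F+\delta e^{-A\Phi}\big),\qquad p=(1-\delta)e^{F-H}\in(0,1).$$
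Since $\Phi\le0$, we have $p\le e^F/\delta$, and by Lemma \ref{Lo},
\begin{equation}\label{H}
\log\delta\le H\le C_T|\log\eps|.
\end{equation}
By convexity, $LH\ge pLF+(1-p)L(-A\Phi)$. We also have $L(-A\Phi)\ge\tr_\Omega\sigma-A(n+1)$. Together with \eqref{Boch}, this gives
\begin{equation}\label{LH}
(LH-\tr_\Omega\sigma)\,\omega^n\ge-A(n+1)\,\omega^n-\frac{nA}\delta\,\omega\wedge\omega_t^{n-1}.
\end{equation}

Consider the following smooth functions of $t\in[0,T]$:
\begin{align*}
I&=n\int_K\Xi(f)\,\sigma\wedge\omega_t^{n-1},&J&=\int_K\xi(f)H\,\omega_t^n,\\
N_1&=\int_K\xi'(f)H\,\omega^n,&N_2&=\int_K\xi''(f)\ddot\Phi H\,\omega^n.
\end{align*}
Integrating by parts on the slice, we find
\begin{align}
I'&=-n\int_K\xi(f)\,\sigma\wedge\Big(\ddot\Phi\,\omega_t^{n-1}-(n-1)\tfrac{\sqrt{-1}}2\partial f_t\wedge\bar\partial f_t\wedge\omega_t^{n-2}\Big)\notag\\
&=-\eps\int_K\xi(f)\tr_\Omega\sigma\ \omega^n.\label{I}
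\end{align}
The second equality comes from expanding $\sigma\wedge\Omega^n=\eps\tr_\Omega\sigma\,\omega^n\wedge\beta$.

By \eqref{MA}, $L$ is symmetric with respect to the measure $\omega^ndt$ on functions independent of $\operatorname{Im}w$. For $g\in C_c^\infty(0,T)$, \eqref{id} gives
$$L\big(g(t)\xi(f)\big)=\eps^{-1}e^Fg''\xi(f)-2g'\xi'(f)+g\,\xi''(f)\ddot\Phi.$$
Multiply this by $\eps H$ and integrate. Since $g$ is arbitrary,
$$J''+2\eps N_1'+\eps N_2=\eps\int_K\xi(f)\,LH\,\omega^n.$$
Combining this with \eqref{LH}, \eqref{I} and \eqref{mass}, we obtain
\begin{equation}\label{conv}
J''+I'+2\eps N_1'+\eps N_2\ge-C\eps/\delta.
\end{equation}

Since $\ddot\Phi>0$ and $\int_0^T\ddot\Phi\,dt=f_0-f_T\le C$, both $\sup|N_1|$ and $\int_0^T|N_2|\,dt$ are at most $C\sup|H|$. Moreover $H=0$ at $t=0$, so $J(0)=0$. We multiply \eqref{conv} by $1-t/T$, integrate over $[0,T]$ and use \eqref{H}. For $\eps$ small this gives
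\begin{equation}\label{sub}
I(0)+J'(0)\le\frac{J(T)}T+\frac1T\int_0^TI\,dt+\frac{C_T}{\delta}\,\eps|\log\eps|.
\end{equation}

We now estimate the terms of \eqref{sub}. At $t=0$ we have
$$I(0)=\frac14\int_K\Xi(f_0)R\,\omega^n\ge0,\qquad\dot H=-(1-\delta)\tr_\omega dd^cf_0+\delta Af_0.$$
As $f_0\,\xi(f_0)\ge0$, an integration by parts gives
$$J'(0)=\int_K\xi(f_0)\dot H\,\omega^n\ge\frac{1-\delta}4\int_K\xi'(f_0)|\nabla f_0|^2\,\omega^n.$$
So the left side of \eqref{sub} is at least $(1-\delta)Q$. By \eqref{fup} and \eqref{mass},
$$I(t)\le nA\int_K(f_t)_+\,\omega\wedge\omega_t^{n-1}\le C\min\{1,1/t\}.$$
Finally $J(T)\le\int_KH(\cdot,T)_+\,\omega_\psi^n$, and this bound does not depend on $\eps$. Letting $\eps\to0$ and then $\delta\to0$, we arrive at
$$\limsup_{\eps\to0}Q\le\frac1T\int_K\Big(\log\frac{\omega_\psi^n}{\omega^n}\Big)_+\omega_\psi^n+\frac{C(1+\log T)}T.$$
By \eqref{psi} the logarithm in the integral is at most $nT+C$. Outside any fixed neighborhood of $x$, the form $\omega_\psi$ is bounded independently of $T$. The lemma therefore follows from \eqref{atom}.
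\end{pf}

The volume ratio enters through the gradient term of $Q$. We use Brendle's isoperimetric inequality \cite{Br}: if $M$ is complete and noncompact with nonnegative Ricci curvature, then every smooth compact domain $D\subset M$ satisfies
\begin{equation}\label{iso}
\operatorname{Area}(\partial D)\ge2n(\theta b_n)^{\frac1{2n}}\Vol(D)^{1-\frac1{2n}}.
\end{equation}

\begin{Lemma}\label{grad}
If the Ricci curvature is nonnegative and $\theta>0$, then
$$\frac14\int_K\xi'(f_0)|\nabla f_0|^2dV\ge n\,\theta^{1/n}b_n\frac{(\lambda-\kappa)^{2n-1}}{(1+\kappa)\lambda^{n-1}}-o(1).$$
\end{Lemma}

\begin{pf}
Let $\mu(s)=\Vol\{f_0>s\}$. We claim that for each fixed $s\in(0,\lambda)$,
\begin{equation}\label{mu}
b_n(\lambda-s)^n-o(1)\le\mu(s)\le b_n\lambda^n+o(1).
\end{equation}
Let $\zeta$ be a fixed smooth function vanishing on $(-\infty,s/2]$, and let $T>8/s$. Integration by parts and \eqref{geo} give
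$$\frac d{dt}\int_K\zeta(f)\,\omega_t^n=-\eps\int_K\zeta'(f)\,\omega^n.$$
Hence $\int_K\zeta(f_0)\,\omega^n=\int_K\zeta(f_T)\,\omega_\psi^n+o(1)$.

By \eqref{fup}, the set $\{f_T>s/2\}$ shrinks to $x$ as $T\to\infty$. Taking $0\le\zeta\le1$ with $\zeta=1$ on $[s,\infty)$ and using \eqref{atom}, we get the upper bound in \eqref{mu}.

Next let $s<s'<\lambda$. Take $0\le\zeta\le1$ with $\zeta=0$ on $(-\infty,s]$ and $\zeta=1$ on $[(s+s')/2,\infty)$. By \eqref{flow}, $\zeta(f_T)=1$ on $\{e^TE<\lambda/s'-1\}$ for large $T$. Rescaling $z$ by $e^{T/2}$, we see that the $\omega_\psi^n$-measure of this set tends to
$$\int_{|z|^2<\lambda/s'-1}\big(\lambda\,dd^c\log(1+|z|^2)\big)^n=\pi^n(\lambda-s')^n.$$
Letting $s'\to s$ proves the claim.

By \eqref{mu},
$$\int_K\xi'(f_0)\,dV\le\frac{1+\kappa}\kappa\big(\mu(\kappa_0)-\mu(\kappa)\big)\le(1+\kappa)\,nb_n\lambda^{n-1}+o(1).$$
For almost every $s\in[\kappa_0,\kappa]$, the set $\{f_0\ge s\}$ is a smooth compact domain in the interior of $K$, of volume at least $\mu(\kappa)$. So the coarea formula, \eqref{iso} and \eqref{mu} give
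$$\int_K\xi'(f_0)|\nabla f_0|\,dV\ge2n\,\theta^{\frac1{2n}}b_n(\lambda-\kappa)^{n-\frac12}-o(1).$$
The lemma now follows from the Cauchy--Schwarz inequality.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T2}]
By \eqref{flow} we have $\Xi(f_0)\ge(\lambda-\kappa-d_x^2-C/T)_+$ on $K$, and $K$ contains $B(x,\sqrt\lambda)$. Since $R\ge0$, Lemma \ref{slope} gives
$$\int_M(\lambda-\kappa-d_x^2)_+R\,dV+\int_K\xi'(f_0)|\nabla f_0|^2dV\le4nb_n\lambda^n+o(1).$$
For the first assertion we discard the second integral. For the second we may assume $\theta>0$, and we estimate that integral by Lemma \ref{grad}. Letting $\eps\to0$, $T\to\infty$ and $\kappa\to0$, in this order, completes the proof.
\end{pf}

\section{Curvature Decay for Arbitrary Volume Growth}

Compact factors of the universal cover do not carry poles of large weight, so we treat them separately.

\begin{Lemma}\label{cpt}
Let $N$ be a compact, simply connected, irreducible K\"ahler manifold of complex dimension $m$ with nonnegative bisectional curvature. Then for all $x\in N$ and $\lambda>0$,
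\begin{equation}\label{fac}
\int_N(\lambda-d_x^2)_+R\,dV\le8m\,b_m\lambda^m.
\end{equation}
\end{Lemma}

\begin{pf}
By Mok's theorem \cite{Mo}, $N$ is either biholomorphic to $\C P^m$, or isometric to an irreducible compact Hermitian symmetric space of rank at least two.

In the first case take an affine chart $z$ centered at $x$. There are $c>0$ and a smooth function $v\le0$ on $N$ with $\omega+dd^cv=c\,dd^c\log(1+|z|^2)$. For $\lambda\le c$ the function
$$\frac\lambda c\,v+\lambda\log\frac{|z|^2}{1+|z|^2}$$
is a pole of weight $\lambda$, and Theorem \ref{T2} applies. The K\"ahler class determines $\int_NR\,dV=4m(m+1)b_mc^{m-1}$. So for $\lambda>c$, the inequality $(\lambda-d_x^2)_+\le(c-d_x^2)_++\lambda-c$ bounds the left side of \eqref{fac} by
$$4mb_m\big(c^m+(m+1)(\lambda-c)c^{m-1}\big)\le4(m+1)b_m\lambda^m\le8mb_m\lambda^m.$$

In the second case $m\ge2$, and $N$ is Einstein with parallel curvature tensor and nonnegative sectional curvature. Before the cut locus, the Jacobian of $\exp_x$ at distance $s$ is a product of factors $\sin(k_is)/(k_is)$, where $\sum k_i^2=R/2m$. Since $\sin y/y\le e^{-y^2/6}$ on $[0,\pi]$, the Jacobian is at most $e^{-Rs^2/12m}$. We also have $Re^{-Rs^2/12m}\le12m/(es^2)$. So the left side of \eqref{fac} is at most
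$$\frac{12m}e\int_{\C^m}\frac{(\lambda-|z|^2)_+}{|z|^2}\,dV=\frac{12m}{e(m-1)}\,b_m\lambda^m\le8mb_m\lambda^m.$$
This proves the lemma.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T1}]
Lifting minimal geodesics from $x$ shows that passing to the universal cover decreases neither the left side of \eqref{main} nor $\theta$. So we may assume that $M$ is simply connected. Put $\lambda=r^2$.

If $M$ has no compact de Rham factor, Lemmas \ref{NT} and \ref{pole} provide a pole of weight $\lambda$ at $x$. Theorem \ref{T2} then gives \eqref{main} with $4n$ in place of $8n$. A compact factor forces $\theta=0$, and positivity of the bisectional curvature at one point forces irreducibility. This proves the last two sentences of the theorem.

Suppose now that there is a compact factor, so that $\theta=0$. Write $M$ as the product of its compact irreducible factors and at most one further factor which itself has no compact factor. By Lemma \ref{cpt} and the case just treated, each of these factors satisfies \eqref{fac}. Let $N$ be one of them, of dimension $m$, and write $M=N\times Y$ and $x=(x',x'')$. By Fubini's theorem and the Bishop volume comparison on $Y$,
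\begin{align*}
\int_M(\lambda-d_x^2)_+R_N\,dV&\le8mb_m\int_Y(\lambda-d_{x''}^2)_+^m\,dV\\
&\le8mb_m\int_{\C^{n-m}}(\lambda-|z|^2)_+^m\,dV=8m\,b_n\lambda^n.
\end{align*}
Summing over the factors gives \eqref{main}.
\end{pf}

\begin{pf}[Proof of the Corollary]
Apply \eqref{main} with radius $(1+1/n)^{1/2}r$. The weight is then at least $r^2/n$ on $B(x,r)$. Since $(1+1/n)^n\le e$ and $1-\theta^{1/n}\le1-\theta$, we obtain \eqref{cv}. Put $G(\tau)=\int_{B(x,\tau)}R\,dV$. The left side of \eqref{log} is at most
$$r^{2-2n}G(r)+(2n-2)\int_s^r\tau^{1-2n}G(\tau)\,d\tau,$$
so \eqref{log} follows from \eqref{cv}.
\end{pf}

\section{Examples}

Given $\theta\in[0,1)$, let $S$ be a complete noncompact convex surface of revolution which outside a compact set is a cone of angle $2\pi\theta$, or a half cylinder if $\theta=0$. By the Gauss--Bonnet formula, $\int_SR\,dV=4\pi(1-\theta)$. The product $M=S\times\C^{n-1}$ has nonnegative bisectional curvature, no compact factor, and asymptotic volume ratio $\theta$. By dominated convergence,
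\begin{align*}
\lim_{r\to\infty}r^{-2n}\int_{B(x,r)}(r^2-d_x^2)R\,dV&=4\pi(1-\theta)\int_{\C^{n-1}}(1-|z|^2)_+\,dV\\
&=4(1-\theta)b_n.
\end{align*}
Hence the powers of $r$ in \eqref{main} and \eqref{cv} are optimal for every $\theta<1$.

The bound $4n(1-\theta^{1/n})b_n$ of Theorem \ref{T1} exceeds this limit by the factor $n(1-\theta^{1/n})/(1-\theta)$. This factor is at most $n$, equals $1$ when $n=1$, and tends to $1$ as $\theta\to1$. For $\C P^1\times\C^{n-1}$ the limit is $8b_n$, so the general constant is also within a factor $n$ of the best one. We do not know the best constants for $n\ge2$.

Finally, let $2n-1<\alpha<2n$. Take instead a convex surface of revolution $S$ whose metric near infinity is $ds^2+s^{2(\alpha-2n+1)}d\phi^2$. On $S\times\C^{n-1}$ the volume of $B(x,r)$ is comparable to $r^\alpha$, and $\int_{B(x,r)}R\,dV$ is comparable to $r^{2n-2}$. Therefore the average decay rate $r^{2n-2-\alpha}$ given by the Corollary is attained for each of these volume growth rates.

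\begin{thebibliography}{99}
\bibitem{BB} R.~Berman and B.~Berndtsson, Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics, J. Amer. Math. Soc. 30 (2017).
\bibitem{Bl} Z.~B\l ocki, A gradient estimate in the Calabi--Yau theorem, Math. Ann. 344 (2009); On geodesics in the space of K\"ahler metrics, in Advances in Geometric Analysis, International Press, 2012.
\bibitem{Bo} S.~Boucksom, Monge--Amp\`ere equations on complex manifolds with boundary, in Lecture Notes in Math. 2038, Springer, 2012.
\bibitem{Br} S.~Brendle, Sobolev inequalities in manifolds with nonnegative curvature, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CZ} B.-L.~Chen and X.-P.~Zhu, Volume growth and curvature decay of positively curved K\"ahler manifolds, Pure Appl. Math. Q. 1 (2005); arXiv:math/0211374.
\bibitem{Ch} X.X.~Chen, The space of K\"ahler metrics, J. Differential Geom. 56 (2000); Space of K\"ahler metrics III, Invent. Math. 175 (2009).
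\bibitem{CLP} X.X.~Chen, L.~Li and M.~P\u aun, Approximation of weak geodesics and subharmonicity of Mabuchi energy, Ann. Fac. Sci. Toulouse 25 (2016); see also Part II, on $\eps$-geodesics, by L.~Li.
\bibitem{DPS} V.~Datar, V.P.~Pingali and H.~Seshadri, Positive bisectional curvature, Ricci mass, and the fundamental group, arXiv:2610.09989.
\bibitem{Do} S.K.~Donaldson, Lower bounds on the Calabi functional, J. Differential Geom. 70 (2005).
\bibitem{Gu} B.~Guan, The Dirichlet problem for complex Monge--Amp\`ere equations and regularity of the pluri-complex Green function, Comm. Anal. Geom. 6 (1998).
\bibitem{HZ} T.~Hao and J.~Zhu, A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound, arXiv:2609.06533.
\bibitem{JL} W.~Jiang and G.~Liu, An $L^1$ bound for Ricci curvature on K\"ahler manifolds, arXiv:2610.28142.
\bibitem{JLi} Y.~Jiang and N.~Li, Curvature integral, volume ratio, bi-Lipschitz for spaces with curvature bounded below, arXiv:2609.29982.
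\bibitem{LW} P.~Li and J.~Wang, Comparison theorem for K\"ahler manifolds and positivity of spectrum, J. Differential Geom. 69 (2005).
\bibitem{Liu1} G.~Liu, Gromov--Hausdorff limits of K\"ahler manifolds and the finite generation conjecture, Ann. of Math. 184 (2016).
\bibitem{Liu3} G.~Liu, Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds, Duke Math. J. 165 (2016).
\bibitem{Liu2} G.~Liu, Complete K\"ahler manifolds with nonnegative Ricci curvature, preprint, 2024.
\bibitem{LS} G.~Liu and G.~Sz\'ekelyhidi, Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below, Geom. Funct. Anal. 32 (2022).
\bibitem{Mo} N.~Mok, The uniformization theorem for compact K\"ahler manifolds of nonnegative holomorphic bisectional curvature, J. Differential Geom. 27 (1988).
\bibitem{Ni} L.~Ni, Ancient solutions to K\"ahler--Ricci flow, Math. Res. Lett. 12 (2005).
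\bibitem{NT} L.~Ni and L.-F.~Tam, Plurisubharmonic functions and the structure of complete K\"ahler manifolds with nonnegative curvature, J. Differential Geom. 64 (2003).
\bibitem{Pe} A.~Petrunin, An upper bound for the curvature integral, St. Petersburg Math. J. 20 (2009).
\bibitem{Ri} R.~Richberg, Stetige streng pseudokonvexe Funktionen, Math. Ann. 175 (1968).
\bibitem{RT} J.~Ross and R.~Thomas, An obstruction to the existence of constant scalar curvature K\"ahler metrics, J. Differential Geom. 72 (2006).
\bibitem{SY} W.-X.~Shi and S.-T.~Yau, A note on the total curvature of a K\"ahler manifold, Math. Res. Lett. 3 (1996).
\bibitem{Xu} G.~Xu, Integral of scalar curvature under volume collapse, arXiv:2609.10160.
\bibitem{Ya} B.~Yang, On a problem of Yau regarding a higher dimensional generalization of the Cohn-Vossen inequality, Math. Ann. 355 (2013).
\bibitem{Yau} S.-T.~Yau, Open problems in geometry, in Chern: A Great Geometer of the Twentieth Century, International Press, 1992.
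\end{thebibliography}
\end{document}
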